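\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\w{\mathcal W}\def\E{\mathcal E}\def\A{\mathcal A}\def\U{\mathcal U}
\def\K{\mathcal K}\def\cS{\mathcal S}\def\cG{\mathcal G}
\def\a{\alpha}\def\e{\varepsilon}\def\s{\sigma}\def\la{\lambda}\def\Id{\mathrm{Id}}

\begin{document}
\title[Accessibility and rigidity near toral automorphisms]{Accessibility and center rigidity near ergodic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the accessibility classes of $C^2$-small perturbations of an arbitrary ergodic toral automorphism $L$. On the universal cover, each perturbation is semiconjugate to the quotient of $L$ by a canonical invariant subspace $V$ of the center. The semiconjugacy is a $C^{1+\text{H\"older}}$ submersion along center leaves, and the accessibility classes are exactly the preimages of the linear ones. Every $V$ occurs. This extends the dichotomy of Rodriguez Hertz to center of any dimension and shows that accessibility can be detected at one periodic point. We also show that a topological conjugacy between two perturbations, if it is homotopic to the identity and respects the stable and unstable foliations, is $C^{1+\text{H\"older}}$ along the center.
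\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Toral automorphisms and their perturbations.}
A matrix $L\in GL(d,\Z)$ defines an automorphism of $\T^d=\R^d/\Z^d$ and a splitting $\R^d=E^s\oplus E^c\oplus E^u$ according to eigenvalues of modulus less than, equal to, and greater than one. We write $E^{su}=E^s\oplus E^u$. The automorphism is ergodic if and only if no eigenvalue is a root of unity.

If $E^c=0$, every Anosov diffeomorphism homotopic to $L$ is topologically conjugate to it \cite{F,M}, and the main question is the regularity of the conjugacy. Kalinin, Sadovskaya, and Wang \cite{KSW} proved that for very weakly irreducible $L$ a $C^1$ conjugacy to a $C^\infty$ diffeomorphism is $C^\infty$. Global rigidity in terms of periodic data was obtained in \cite{KS,Wa}.

From now on $L$ is ergodic and $E^c\ne0$. In this case \cite{KSW} gives a similar bootstrap for $C^{1+\text{H\"older}}$ conjugacies, but a conjugacy need not exist even for a small perturbation $f$. Thus two questions come before the bootstrap.

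(Q1) How much of the conjugacy survives, and what obstructs the rest?

(Q2) Is the surviving part differentiable along the center?

A $C^1$-small perturbation $f$ has a lift $F:\R^d\to\R^d$ close to $L$, a splitting $\E^s\oplus\E^c\oplus\E^u$, and corresponding foliations $\w^s,\w^c,\w^u$. The \emph{accessibility class} of a point, in $\T^d$ or in $\R^d$, is the set of points joined to it by finitely many stable and unstable arcs. The map $f$ is \emph{accessible} if $\T^d$ is a single class.

For $\dim E^c=2$ the answers come from the work of F.~Rodriguez Hertz on stable ergodicity \cite{RH}. For totally irreducible $L$ he showed that a volume-preserving perturbation, small in $C^5$ (in $C^{22}$ if $d=4$), is either accessible or topologically conjugate to $L$. This dichotomy underlies the partially hyperbolic rigidity theorems in \cite{GKS} and \cite[Corollary 1.6]{KSW}. Argentieri and Ulliana \cite{AU} removed the irreducibility assumption, with $C^{22}$ closeness, and Petkovi\'c \cite{Pe} constructed the conjugacy in their setting. These proofs use the topology of two-dimensional center leaves and KAM theory. We know of no published classification for larger center.

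\subsection{The maximal linear factor.}
Our main result answers both questions for every ergodic $L$. We do not assume irreducibility, semisimplicity, or preservation of volume.

\begin{theorem}\label{main}
Let $L$ be an ergodic automorphism of $\T^d$. There are $\kappa>0$ and a $C^2$ neighborhood $\U$ of $L$ such that for each $f\in\U$ there are an $L$-invariant subspace $V=V(f)\subset E^c$ and a continuous surjection $H:\R^d\to\R^d/V$ with the following properties.
\begin{enumerate}
\item[(i)] $H\circ F=L\circ H$, and $H(x+n)=H(x)+n$ for all $n\in\Z^d$.
\item[(ii)] Points $x,y\in\R^d$ lie in the same accessibility class if and only if $H(x)-H(y)\in(E^{su}\oplus V)/V$.
\item[(iii)] The restriction of $H$ to each center leaf is a $C^{1+\kappa}$ submersion onto a coset of $E^c/V$. Its derivative is continuous on $\T^d$.
\item[(iv)] If $V'\subset E^c$ is $L$-invariant and some continuous map $\R^d\to\R^d/V'$ satisfies {\rm(i)}, then $V\subset V'$.
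\end{enumerate}
\end{theorem}

Thus every center direction is either reached by stable and unstable paths or belongs to a linear factor. The proof needs closeness in $C^2$, and we do not know whether the full statement holds in a $C^1$ neighborhood.

\subsection{Regularity of conjugacy between two perturbations.}
The differentiability in (iii) does not depend on one of the two systems being linear.

\begin{theorem}\label{conj}
Let $f,f'\in\U$ and let $h$ be a homeomorphism homotopic to the identity with $h\circ f=f'\circ h$. Suppose that $h$ takes stable and unstable leaves of $f$ into those of $f'$. Then $h$ maps center leaves to center leaves by $C^{1+\kappa}$ diffeomorphisms, with derivative continuous on $\T^d$. In particular, $h$ preserves center eigenvalues at periodic points and center Lyapunov exponents of invariant measures.
\end{theorem}

Stable and unstable leaves are characterized by their rates of contraction. Hence, for small $\U$, the assumption on the leaves holds whenever $h$ is $\frac12$-H\"older.

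\subsection{Applications.}
The two extreme values of $V$ give the two alternatives of \cite{RH}.

\begin{corollary}\label{extreme}
A map $f\in\U$ is accessible if and only if $V(f)=E^c$. It is topologically conjugate to $L$ if and only if $V(f)=0$, and this holds if and only if each accessibility class in $\R^d$ meets each center leaf in one point.
\end{corollary}

If $\dim E^c=2$ there are no other invariant subspaces, so we obtain the dichotomy of \cite{RH,AU,Pe} in a $C^2$ neighborhood. In any dimension there is a simple test for accessibility.

\begin{corollary}\label{test}
Let $f\in\U$. If $f^k(p)=p$, then $L^k|_{E^c/V}$ is a linear quotient of $D_pf^k|_{\E^c}$. Every ergodic invariant measure has at least $\dim E^c/V$ zero Lyapunov exponents. In particular, if for one periodic point $D_pf^k|_{\E^c}$ and $L^k|_{E^c}$ have no common eigenvalue, then $f$ is accessible.
\end{corollary}

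The classification is sharp, and so the dichotomy fails whenever $\dim E^c>2$.

\begin{corollary}\label{realize}
Every $L$-invariant subspace of $E^c$ equals $V(f)$ for some volume-preserving $f$ arbitrarily $C^\infty$-close to $L$.
\end{corollary}

\subsection{Proof strategy.}
Stable and unstable holonomies, combined with integer translations, act on the center leaf through a fixed point. Short paths give maps close to translations, but these reach only a fixed scale. We get to all smaller scales using $f$ itself. For suitable $N$ the map $L^N-I$ is an invertible contraction of $E^c$. Hence iterated commutators with $f^N$ give holonomies that are close to translations at every scale, with summable errors in the derivative. This replaces KAM theory. The use of iterated commutators goes back to Zassenhaus, and for diffeomorphisms to Ghys \cite{Gh}. It was applied to minimality and rigidity by Rebelo and Loray \cite{Re,LR}.

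Integer translations commute with holonomies. Together with the above, this shows that nearby accessibility classes stay close everywhere. Their closures then form an abelian group, whose characters give $H$. Near-translations also control second differences of $H$, which gives (iii).

It remains to prove that the classes are closed. A classical argument with minimal carriers of cohomology classes shows that they are locally compact in the center leaf, in a suitable local sense. They are then manifolds by the homogeneity theorem of \cite{RSS}, a tool used in partially hyperbolic dynamics in \cite{Wi,RHV}. Finally, the near-translations force their tangent spaces to be almost constant, so they are graphs.

\section{Proof of Theorem \ref{main}}

\subsection{Coordinates and holonomies.}
We write $F=L+R$ with $R$ periodic and $C^2$-small. Since $L-I$ is invertible, $f$ has a fixed point. Moving any fixed point $q$ to the origin replaces $R$ by $R(\cdot+q)-R(q)$, so we assume that $F(0)=0$.

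We use the following standard facts \cite{HPS}, \cite[Section 2]{RH}. For $*=s,u,c,cs,cu$ there is a foliation $\w^*$ of $\R^d$ tangent to $\E^*$ and invariant under $F$ and $\Z^d$. Its leaves are graphs over $E^*$ with Lipschitz constants tending to $0$ as $\|R\|_{C^1}\to0$. The center leaves are the intersections of leaves of $\w^{cs}$ and $\w^{cu}$.

Superscripts will denote components in $E^s\oplus E^c\oplus E^u$. As in \cite{F}, the limits
$$H^u(x)=\lim_{k\to\infty}L^{-k}(F^kx)^u,\qquad H^s(x)=\lim_{k\to\infty}L^{k}(F^{-k}x)^s$$
differ from $x^u$ and $x^s$ by continuous periodic functions, and they semiconjugate $F$ to $L$. The map $H^u$ is constant on the leaves of $\w^{cs}$, since distances in them grow slowly. It is injective on each unstable leaf, since distances there tend to infinity. It maps this leaf onto $E^u$, being a bounded perturbation of the projection. Similar statements hold for $H^s$. Hence
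$$\Theta(x)=H^s(x)+x^c+H^u(x)$$
is a homeomorphism which commutes with $\Z^d$, fixes $0$, and takes center leaves to cosets of $E^c$. On each center leaf it is the linear projection followed by a translation. \emph{From now on we work in the coordinates $\Theta$.} In them
$$F(a+z)=La+F_a(z),\qquad a\in E^{su},\ z\in E^c.$$
For $v\in E^s$ (respectively $v\in E^u$) let $\phi_v(x)$ be the point of $\w^s(x)$ (respectively $\w^u(x)$) that lies in $x+v+E^c$. This defines continuous actions of $E^s$ and $E^u$ commuting with $\Z^d$, and
$$\phi_v(a+z)=a+v+\varphi_{v,a}(z),\qquad F\circ\phi_v=\phi_{Lv}\circ F.$$
For $v\in E^{su}$ we put $\Phi_v=\phi_{v^s}\circ\phi_{v^u}$. The next statement is a uniform version of known results \cite{PSW,Br}.

\begin{proposition}\label{hol}
There is $\a\in(0,1)$ depending only on $L$ such that for any $b,\delta>0$ and all $f$ sufficiently $C^2$-close to $L$, the maps $F_a$ and $\varphi_{v,a}$ are $C^{1+\a}$ diffeomorphisms and
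$$\|F_a-L\|_{C^{1+\a}(E^c)}\le\delta,\qquad \|\varphi_{v,a}-\Id\|_{C^{1+\a}(E^c)}\le\delta\qquad\text{for all $a$ and all }|v|\le b.$$
\end{proposition}

Let $\cG$ be the group of maps $g(x)=w(x)+n$, where $w$ is a finite composition of maps $\phi_v$ and $n\in\Z^d$. We regard $g$ as given together with this presentation, so that $n=n(g)$ is a homomorphism. The group $\cG$ is normalized by $F$, and $n(FgF^{-1})=Ln(g)$. Denoting by $\A(x)$ the accessibility class of $x$ in $\R^d$, we have
\begin{equation}\label{class}
\A(g(x))=\A(x)+n(g).
\end{equation}
Let $G\subset\cG$ be the stabilizer of the leaf $E^c$, and let $G_0=\{g\in G:n(g)=0\}$. The $G_0$-orbit of $x\in E^c$ is $\A(x)\cap E^c$. Derivatives of elements of $\cG$ are always taken along center leaves.

\subsection{Near-translations at all scales.}\label{scales}
Let $\mu_1,\dots,\mu_p$ be the eigenvalues of $L|_{E^c}$. The closure of $\{(\mu_1^k,\dots,\mu_p^k):k\ge1\}$ is a compact group which projects onto each coordinate circle. So its Lie algebra contains a vector with no zero coordinate. It follows that there is $K\ge1$, depending only on $L$, such that for every small $\e>0$ there is $N\ge1$ with
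$$2\e/K\le|\mu_i^N-1|\le\e/2\quad\text{for all }i.$$
We define $\s$, $\theta$, $\kappa$, $\eta$ by
$$\s=\e^{\a/4},\qquad (\e/K)^\theta=\e,\qquad 1+\kappa=\theta^2(1+\a/4),\qquad \eta=\e/(100K).$$
Let $M\ge4$ be the absolute constant from Section \ref{comm}. We fix $\e<1/100$ so small that
\begin{equation}\label{eps}
M\s\le1,\qquad M\e\le\s,\qquad K\s\le1/2,\qquad \kappa>0,
\end{equation}
and we fix a corresponding $N$. We choose a Euclidean norm on $E^c$ in which the semisimple part of $L$ is orthogonal and the unipotent part is very close to $I$. Then for $f$ close to $L$ the map $T=F^N|_{E^c}$ fixes $0$, and both $Q=D_0T-I$ and $Q_0=L^N|_{E^c}-I$ satisfy
\begin{equation}\label{Q}
\|Q\|\le\e,\qquad\|Q^{-1}\|\le K/\e.
\end{equation}
We denote by $B(r)$ the closed ball of radius $r$ centered at $0$, and put
$$\Omega_j=Q^jB(1),\qquad B_j=B(10\e^{j/2}),\qquad\rho_j=\tfrac14(\e/K)^j.$$
Thus $B(4\rho_j)\subset\Omega_j\subset B(\e^j)$ and $\Omega_{j+1}\subset\e\,\Omega_j$.

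The subspace $E^{su}$ is dense in $\T^d$. Otherwise a nonzero integer covector vanishes on it. The orbit of this covector spans a rational invariant subspace with eigenvalues of modulus one, and these are roots of unity by Kronecker's theorem. Equivalently, $\{n^c:n\in\Z^d\}$ is dense in $E^c$. We choose a finite set $\mathcal N\subset\Z^d$ whose center components form an $\e/(2K)$-dense subset of $B(1)$. We define finite sets $\cS_j\subset G$ by
$$\cS_0=\{\Phi_{-n^{su}}+n:\ n\in\mathcal N\},\qquad\cS_{j+1}=\{F^NgF^{-N}g^{-1}:\ g\in\cS_j\}.$$

\begin{definition}
A diffeomorphism $g$ of a Euclidean space is \emph{small of order $j$} if $|g(0)|\le2\e^j$ and on $B_j$ we have $\|Dg-I\|\le\eta\s^j$ and $[Dg]_\a\le\eta M^j$. Here $[\,\cdot\,]_\a$ is the H\"older seminorm.
\end{definition}

\begin{proposition}\label{gen}
If $f$ is sufficiently $C^2$-close to $L$, then each $g\in\cS_j$ is small of order $j$ on $E^c$. For each $y\in\Omega_j$ there is $g\in\cS_j$ with $g^{-1}(y)\in\Omega_{j+1}$.
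\end{proposition}

A small map of order $k\ge1$ takes $B_k$ into $B_{k-1}$. Hence if $g_k$ is small of order $k$ for $i\le k\le j$, the chain rule shows that $g=g_ig_{i+1}\cdots g_j$ satisfies
\begin{equation}\label{prod}
|g(0)|\le3\e^i,\qquad\text{and on $B_j$}\qquad\|Dg-I\|\le2\eta\s^i,\quad[Dg]_\a=O(M^j).
\end{equation}
Since $M\e^\a\le\s$, on $B(10\e^j)$ the map $g$ differs from its affine part at $0$ by $O(\s^j\e^j)$.

By density of $E^{su}$ there is $b$ such that for each $x\in\R^d$ some $n\in\Z^d$ satisfies $|(x-n)^c|\le1/2$ and $|(x-n)^{su}|\le b$. The map
\begin{equation}\label{star}
g_*=\Phi_{(x-n)^{su}}+n
\end{equation}
takes $E^c$ onto $x+E^c$. We choose $\U$ so small that Proposition \ref{gen} holds and all the maps $g_*$ are $\eta$-close in $C^{1+\a}$ to the translations by $x^{su}+n^c$. In particular, $|g_*^{-1}(x)|\le2/3$.

\begin{lemma}\label{move}
{\rm(a)} For $y\in\Omega_i$ and $j\ge i$ there is a product $g=g_i\cdots g_j$ with $g_k\in\cS_k$ such that $g^{-1}(y)\in\Omega_{j+1}$. It satisfies $|g(0)-y|\le2\e^{j+1}$.

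{\rm(b)} For $x\in\R^d$ and $j\ge0$ there is $g\in\cG$ with $g(E^c)=x+E^c$, $g^{-1}(x)\in\Omega_{j+1}$, and $\|Dg-I\|\le4\eta$ on $B_j$.

{\rm(c)} In {\rm(b)}, and in {\rm(a)} with $i=0$, the map $g^{-1}$ takes the center ball of radius $\rho_j$ around the given point into $\Omega_j$.

{\rm(d)} Every $\cG$-orbit is dense in $\R^d$, and every $G$-orbit is dense in $E^c$.
\end{lemma}

\begin{proof}
Part (a) follows by iterating Proposition \ref{gen} and using \eqref{prod}. For (b) we apply (a) to $g_*^{-1}(x)\in\Omega_0$ and compose with $g_*$. In (c) the image lies in $\Omega_{j+1}+B(2\rho_j)\subset(\e+\frac12)\Omega_j$. For (d), if $g$ and $g'$ are given by (b) for $x$ and $x'$, then $g'g^{-1}(x)$ lies in $x'+E^c$ within $3\e^{j+1}$ of $x'$.
\end{proof}

\subsection{The three main steps.}
The following propositions are proved in Sections \ref{Sfactor}, \ref{Sreg}, and \ref{Sclosed}.

\begin{proposition}\label{factor}
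There are an $L$-invariant subspace $V\subset E^c$ and a continuous map $H^c:\R^d\to E^c/V$ with
$$H^c(0)=0,\qquad H^c\circ F=L\circ H^c,\qquad H^c(x+n)=H^c(x)+n^c,$$
whose fibers are the closures of the accessibility classes. Moreover, let $u:\R^d\to\R$ be a continuous function constant on accessibility classes, and let $\xi$ be a linear form such that $u-\xi$ is periodic. Then $\xi$ vanishes on $E^{su}\oplus V$.
\end{proposition}

\begin{proposition}\label{reg}
Let $u$ be a continuous map from $E^c$ to a Euclidean space with $u(0)=0$. Suppose that for each $j$ and each $g\in\cS_j$ there is a diffeomorphism $g'$, small of order $j$, with $u\circ g=g'\circ u$. Then $u$ is $C^{1+\kappa}$ on $B(3/4)$.
\end{proposition}

\begin{proposition}\label{closed}
Every accessibility class in $\R^d$ is closed.
\end{proposition}

We now deduce Theorem \ref{main} for $H=H^s+H^c+H^u$. Part (i) is clear, and (ii) follows from Propositions \ref{factor} and \ref{closed}. On each center leaf $H^c$ is a bounded perturbation of the linear projection to $E^c/V$. Hence it is onto, and so is $H$.

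For $g\in\cG$ we have $H^c\circ g=H^c+n(g)^c$. For $g\in\cS_j$ we have $n(g)^c=Q_0^jn^c$ with $n\in\mathcal N$, so the translation by this vector is small of order $j$. By Proposition \ref{reg}, $H^c$ is $C^{1+\kappa}$ on $B(3/4)$. Using the maps \eqref{star} we see that it is $C^{1+\kappa}$ on all center leaves, with uniform bounds. As $H^c$ is continuous, interpolation shows that its center derivative is continuous. The set where this derivative has maximal rank is open and $\cG$-invariant, so the rank is constant by Lemma \ref{move}(d). It equals $\dim E^c/V$, since otherwise the image of a leaf would have measure zero. This proves (iii).

Let $H'$ be as in (iv), and let $u$ be its component in $E^c/V'$. If $y\in\w^s(x)$, then uniform continuity gives $L^k(u(x)-u(y))\to0$ as $k\to\infty$. All eigenvalues of $L$ on $E^c/V'$ have modulus one, so $u(x)=u(y)$. The same holds on unstable leaves. The last part of Proposition \ref{factor} now gives $V\subset V'$. \qed

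\section{Proofs of Propositions \ref{hol} and \ref{gen}}

\subsection{Holonomy estimates.}
The conclusion of Proposition \ref{hol} does not depend on the norm, so here we use an adapted one. Let $\la<1$ bound the contraction of $F$ on stable leaves and of $F^{-1}$ on unstable leaves. For any $\gamma>0$ we can arrange that $\|DF_a^{\pm1}\|\le e^\gamma$ for all $f$ close to $L$. The bundle $\E^c$ is $\beta$-H\"older, where $\beta\in(0,1)$ depends only on $L$ and the constant is bounded on a $C^2$ neighborhood \cite[Section 6.1]{BS}. Hence $[DF_a]_\beta$ is uniformly bounded. Let $F_a^k$ denote the map of $E^c$ given by the restriction of $F^k$ to $a+E^c$. By the chain rule, $F_a^k$ and its inverse have derivatives bounded by $e^{\gamma k}$, with $\beta$-seminorms $O(e^{2\gamma k})$.

Let $v\in E^s$ with $|v|\le b$, and put $\psi_k=(F^k_{a+v})^{-1}\circ F_a^k$, so that $\psi_0=\Id$. The orbits of $x$ and $\phi_v(x)$ are $O(\la^k)$-close at time $k$. Therefore
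$$\|\psi_k-\varphi_{v,a}\|_{C^0}=O(\la^ke^{\gamma k}),\qquad\|D\psi_k\|_{C^\beta}=O(e^{4\gamma k}).$$
Interpolation gives
$$\|\psi_{k+1}-\psi_k\|_{C^{1+\beta/2}}=O(\la^{tk}e^{4\gamma k}),\qquad t=\beta/(2+2\beta).$$
For small $\gamma$ this is summable, so $\varphi_{v,a}-\Id$ is uniformly bounded in $C^{1+\beta/2}$. The same holds for $v\in E^u$, and the inverse of $\varphi_{v,a}$ is $\varphi_{-v,a+v}$.

As $f\to L$, the slopes of the stable and unstable leaves tend to $0$, and hence $\varphi_{v,a}-\Id\to0$ uniformly. Also $\|F_a-L\|_{C^0}\le\|R^c\|_{C^0}$. A second interpolation gives the estimates with $\a=\beta/4$. Holonomies with $|v|>b$ are compositions of shorter ones. \qed

\subsection{Commutator estimates.}\label{comm}
By Proposition \ref{hol} we can assume that $[DT]_\a\le\delta$ and $\|DT-I\|\le\e+\delta$. We can also assume that the element $g_0\in\cS_0$ corresponding to $n\in\mathcal N$ is $\delta$-close in $C^{1+\a}$ to the translation by $n^c$. Here $\delta$ will be chosen small in terms of $\e$. On $E^c$ we have $g_{j+1}=Tg_jT^{-1}g_j^{-1}$. Let $\eta_j$ and $s_j$ be the supremum of $\|Dg_j-I\|$ and the seminorm $[Dg_j]_\a$ on $B_j$.

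Suppose that $g=g_j$ is small of order $j$, and let $z\in B_{j+1}\subset B(\e^{j/2})$. Since $g$ is close to a translation on $B_j$, the points
$$z_1=g^{-1}(z),\qquad z_2=T^{-1}(z_1),\qquad z_3=g(z_2)$$
lie in $B_j$. We have
$$Dg_{j+1}(z)=DT(z_3)\,Dg(z_2)\,DT(z_2)^{-1}\,Dg(z_1)^{-1}.$$
All four factors are within $1/10$ of $I$. Hence, for an absolute constant $C_0\ge2$,
$$s_{j+1}\le C_0(s_j+\delta).$$
Now replace the four factors by their values at $0$. This changes the product by $O((s_j+\delta)\e^{j\a/2})$. The result is the commutator of $I+Q$ and $Dg(0)$, which is within $O(\e\eta_j)$ of $I$. Increasing $C_0$, we get
$$\eta_{j+1}\le C_0\,\e\,\eta_j+\tfrac12C_0(s_j+\delta)\,\e^{j\a/2}.$$
We set $M=2C_0$. As long as the induction continues, the first inequality gives $s_j\le\delta M^j$. By \eqref{eps} the second then gives $\eta_{j+1}\le\frac\s2\eta_j+C_0\delta\s^j$, and so $\eta_j\le(M\delta/\s)\,\s^j$.

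Next take $z=0$. Then $z_1,z_2,z_3$ are $O(\e^j)$. Up to errors $O(\delta\s^{j-1}\e^j)$ we have
$$z_1=-g(0),\qquad z_2=(I+Q)^{-1}z_1,\qquad z_3=z_2+g(0),\qquad g_{j+1}(0)=(I+Q)z_3.$$
Hence $g_{j+1}(0)=Qg_j(0)+O(\delta\s^{j-1}\e^j)$. By \eqref{Q},
$$|Q^{-j-1}g_{j+1}(0)-Q^{-j}g_j(0)|=O\big(\delta K\e^{-1}\s^{-1}(K\s)^j\big).$$
This is summable in $j$. So if $\delta$ is small enough, independently of $j$, then
\begin{equation}\label{digit}
|Q^{-j}g_j(0)-n^c|\le\eta
\end{equation}
at every stage. In particular $|g_{j+1}(0)|\le2\e^{j+1}$. If also $M\delta/\s\le\eta$, then $g_{j+1}$ is small of order $j+1$, and the induction is complete.

Finally, let $y\in\Omega_j$ and choose $n\in\mathcal N$ with $|Q^{-j}y-n^c|\le\e/(2K)$. The point $z=g_j^{-1}(y)$ lies in $B(4\e^j)$, so $|z-y+g_j(0)|\le4\eta\s^j\e^j$. Using \eqref{digit} we get
$$|Q^{-j}z|\le\e/(2K)+\eta+4\eta(K\s)^j\le\e/K.$$
Thus $z\in\Omega_{j+1}$. \qed

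\section{Proof of Proposition \ref{factor}}\label{Sfactor}

\subsection{Nearby classes stay close.}
We denote by $d_H$ the Hausdorff distance between subsets of $\R^d$.

\begin{lemma}\label{equi}
The map $x\mapsto\overline{\A(x)}$ is uniformly continuous with respect to $d_H$.
\end{lemma}

\begin{proof}
Let $\tau\in\cS_j$ and $x\in\R^d$, and take $g$ from Lemma \ref{move}(b). The points $g^{-1}(x)$ and $\tau^{\pm1}g^{-1}(x)$ lie in $B(4\e^j)$. Hence $g\tau^{\pm1}g^{-1}(x)$ is within $6\e^j$ of $x$. By \eqref{class} this point belongs to $\A(x)\pm n(\tau)$. Since $x$ is arbitrary,
$$d_H(\A,\A+n(\tau))\le6\e^j\quad\text{for every class }\A.$$

Now let $y\in\Omega_i$ and take $g=g_i\cdots g_j$ from Lemma \ref{move}(a). Summing, we get $d_H(\A,\A+n(g))\le7\e^i$ for every class $\A$. As $j\to\infty$ we have $g(0)\to y$ and $g^{-1}(y)\to0$. A point of $\A(y)$ has the form $w(y)$, where $w$ is a composition of holonomies. It is the limit of the points $w(g(0))\in\A(0)+n(g)$, so it lies within $7\e^i$ of $\A(0)$. Similarly, $w(0)$ is the limit of the points $w(g^{-1}y)\in\A(y)-n(g)$. Thus $d_H(\A(y),\A(0))\le7\e^i$.

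If $x$ and $x'$ lie in one center leaf and $|x-x'|\le\rho_j$, then by Lemma \ref{move}(c) one element of $\cG$ takes both into $\Omega_j$. It translates both classes by the same vector, so $d_H(\A(x),\A(x'))\le14\e^j$. For arbitrary nearby points we first move $x$ to the center leaf of $x'$ by $\Phi_v$ with small $v$.
\end{proof}

\subsection{The space of classes.}
By Lemma \ref{equi}, if $y\in\overline{\A(x)}$ then $\overline{\A(y)}=\overline{\A(x)}$. So the closures of the classes partition $\R^d$ into connected sets, at finite Hausdorff distances from each other. Let $\mathcal Y$ be the set of these closures with the metric $d_H$, and let $\pi:\R^d\to\mathcal Y$ be the projection, which is continuous. The closed $r$-ball around $\pi(x)$ is contained in the image of the closed $r$-ball around $x$, so it is compact. It follows that the isometry group of $\mathcal Y$ is locally compact and acts properly.

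The group $\Z^d$ acts on $\mathcal Y$ by isometries, with dense orbits by Lemma \ref{move}(d). Its closure in the isometry group is abelian and transitive, hence simply transitive. This makes $\mathcal Y$ a locally compact abelian group on which $\Z^d$ acts by translations.

For a continuous character $\chi$ of $\mathcal Y$ we write $\chi\circ\pi=e^{2\pi iu}$ with $u:\R^d\to\R$ continuous. The function $u$ is constant on the fibers of $\pi$, as they are connected. Also $u(x+n)-u(x)$ does not depend on $x$, so $u-\xi$ is periodic for some linear form $\xi$. Since characters separate points, such functions $u$ separate the fibers of $\pi$.

Let $\Xi$ be the space of all linear forms $\xi$ for which there is a continuous function $u_\xi$, constant on accessibility classes, with $u_\xi(0)=0$ and $u_\xi-\xi$ periodic. The difference of two such functions is $\cG$-invariant, and hence zero by Lemma \ref{move}(d). So $u_\xi$ is unique and depends linearly on $\xi$. Moreover $\Xi$ is $L$-invariant and $u_\xi\circ F=u_{\xi\circ L}$.

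Being invariant, $\Xi$ contains with each form its three components. Suppose that $\xi\in\Xi$ vanishes on $E^c$. Then $\xi(v)=\xi(\phi_v(x)-x)$ is bounded for $v\in E^s\cup E^u$, so $\xi=0$. Therefore all forms in $\Xi$ vanish on $E^{su}$. Let $V\subset E^c$ be their common kernel in $E^c$, and define $H^c:\R^d\to E^c/V$ by
$$\xi(H^c(x))=u_\xi(x)\quad\text{for all }\xi\in\Xi.$$
This map has all the stated properties. \qed

\section{Proof of Proposition \ref{reg}}\label{Sreg}

For a product $g=g_i\cdots g_j$ with $g_k\in\cS_k$ we write $g'=g_i'\cdots g_j'$. Then $u\circ g=g'\circ u$, and both $g$ and $g'$ satisfy \eqref{prod}.

\subsection{H\"older continuity.}
By Lemma \ref{move}(a), each $y\in\Omega_i$ is a limit of points $g(0)$ with $g=g_i\cdots g_j$. Since $u(g(0))=g'(0)$, we get
\begin{equation}\label{size}
|u|\le3\e^i\quad\text{on }\Omega_i.
\end{equation}
Let $x\in\Omega_0$ and $|x'-x|\le\rho_j$. By Lemma \ref{move}(c) there is $g=g_0\cdots g_j$ such that $g^{-1}(x)$ and $g^{-1}(x')$ lie in $\Omega_j$. From $u=g'\circ u\circ g^{-1}$ and \eqref{size} we obtain $|u(x)-u(x')|\le12\e^j$. Hence $u$ is $\theta$-H\"older on $\Omega_0$.

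\subsection{Second differences.}
Let $j\ge1$ and $e_j=(\s\e)^{j\theta}$. For $y,v\in\Omega_j$ we take $g=g_j\cdots g_{2j}$ from Lemma \ref{move}(a), so that $|g(0)-y|\le\e^{2j}$. The points $v$ and $u(v)$ lie in the balls $B_{2j}=B(10\e^j)$ of the respective spaces. So \eqref{prod} gives
$$g(v)=y+v+O(\s^j\e^j),\qquad u(g(v))=g'(u(v))=u(g(0))+u(v)+O(\s^j\e^j).$$
By H\"older continuity,
\begin{equation}\label{add}
u(y+v)=u(y)+u(v)+O(e_j)\quad\text{for all }y,v\in\Omega_j.
\end{equation}

Now let $x\in\Omega_0$ and $\rho_{j+1}<|v|\le\rho_j$. Take $g=g_0\cdots g_j$ with $y=g^{-1}(x)\in\Omega_{j+1}$. On $B(10\e^j)$ both $g$ and $g'$ are affine up to $O(\s^j\e^j)$, with linear parts close to $I$. Thus
$$g^{-1}(x\pm v)=y\pm v'+O(\s^j\e^j),\qquad v'=Dg(0)^{-1}v\in\Omega_j.$$
Applying \eqref{add} to the pairs $(y,v')$, $(y,-v')$, and $(v',-v')$ gives
$$u(y+v')+u(y-v')-2u(y)=O(e_j).$$
Using H\"older continuity once more and then applying $g'$, we obtain
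$$u(x+v)+u(x-v)-2u(x)=O(e_j)=O(|v|^{1+\kappa}).$$
The last step holds since $\e^j=O(|v|^\theta)$ and $e_j=\e^{j\theta(1+\a/4)}$. As $0<\kappa<1$, a continuous function with this bound is $C^{1+\kappa}$ in the interior of $\Omega_0$ \cite[Chapter V]{St}. \qed

\section{Proof of Proposition \ref{closed}}\label{Sclosed}

The map $(v,z)\mapsto\Phi_v(z)$ is a homeomorphism from $E^{su}\times E^c$ to $\R^d$. It identifies each accessibility class with the product of $E^{su}$ and a $G_0$-orbit. So it suffices to show that the $G_0$-orbits in $E^c$, which we simply call orbits, are closed.

\subsection{Plaques.}
Let $P_m$ be the vector space of tuples $(v_1,\dots,v_{2m})$ with zero sum and with entries alternately in $E^s$ and $E^u$. A tuple defines the element $\phi_{v_{2m}}\cdots\phi_{v_1}$ of $G_0$, and every element arises in this way. A \emph{path} is a continuous curve $g_s$, $0\le s\le1$, in some $P_m$ such that $g_0$ acts as the identity. Products and inverses of paths, and their conjugates by elements of $G$, are paths.

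Let $U\subset E^c$ be open. The \emph{$U$-plaque} of $x\in U$ is the set of points $g_1(x)$, where $g_s$ is a path with $g_s(x)\in U$ for all $s$. The $U$-plaques partition $U$. The set $\{g\in P_m:g(x)\in U\}$ is open, and each of its components is mapped into one plaque. Hence an orbit contains at most countably many $U$-plaques, and each of them is $\s$-compact.

We use two results. The first is Alexandrov's characterization of dimension \cite[Chapter VIII]{HW}. If a compact metric space $X$ has finite dimension $k$, then its \v Cech cohomology with integer coefficients satisfies $\check H^{k}(X,Y)\ne0$ for some closed $Y\subset X$, and $\check H^{l}(X,Y)=0$ for all closed $Y$ and all $l>k$. The second is the following.

\begin{theorem}[\cite{RSS}]\label{hom}
Let $\Sigma$ be a locally compact subset of a Euclidean space. Suppose that for any $y,y'\in\Sigma$ there is a $C^1$ diffeomorphism between neighborhoods $W$ of $y$ and $W'$ of $y'$ which takes $y$ to $y'$ and $W\cap\Sigma$ onto $W'\cap\Sigma$. Then $\Sigma$ is a $C^1$ submanifold.
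\end{theorem}

\begin{lemma}\label{plaque}
Each $x\in E^c$ has a neighborhood $U$ such that the $U$-plaque of $x$ is an embedded $C^1$ submanifold.
\end{lemma}

\begin{proof}
Let $k$ be the largest dimension of a compact subset of the orbit of $x$. Choose such a subset $X$, a closed set $Y\subset X$, and $0\ne\omega\in\check H^k(X,Y)$. By continuity of \v Cech cohomology and Zorn's lemma, there is a minimal closed set $S$ with $Y\subset S\subset X$ such that the restriction $\omega_S\in\check H^k(S,Y)$ is nonzero. Clearly $S\ne Y$. Put $U=E^c\setminus Y$.

We claim that $S\setminus Y$ is a union of $U$-plaques. Suppose not. Then there are $y\in S\setminus Y$ and a path $g_s$ with $g_s(y)\notin Y$ for all $s$ and $g_1(y)\notin S$. Choose an open neighborhood $W$ of $y$ disjoint from $g_1^{-1}(S)$ and from all the sets $g_s^{-1}(Y)$. Let
$$Z=\bigcup_sg_s^{-1}(S),\qquad Z'=Z\setminus W,\qquad S'=S\setminus W.$$
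By minimality, $\omega_S$ vanishes on $(S',Y)$, so it comes from $\check H^k(S,S')=\check H^k(S\cup Z',Z')$. The set $Z$ is a compact subset of the orbit, so $\check H^{k+1}(Z,S\cup Z')=0$. Hence $\omega_S$ is the restriction of a class $\omega'\in\check H^k(Z,Z')$. But the maps $g_s^{-1}:(S,Y)\to(Z,Z')$ form a homotopy from the inclusion to a map with image in $Z'$. So $\omega_S=0$, a contradiction.

The locally compact set $S\setminus Y$ is thus a countable union of $\s$-compact plaques. By Baire's theorem one of them, $\Sigma$, has an interior point in $S\setminus Y$. Let $y,y'\in\Sigma$ be joined by a path $g_s$. For $z$ near $y$ the curve $g_s(z)$ stays in $U$, so $z$ and $g_1(z)$ lie in the same plaque. Hence $g_1$ maps the germs of $S$ and $\Sigma$ at $y$ onto their germs at $y'$. It follows that $\Sigma$ is open in $S\setminus Y$, and so it is locally compact. By Theorem \ref{hom} it is a $C^1$ submanifold. It remains to apply an element of $G_0$ taking a point of $\Sigma$ to $x$.
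\end{proof}

We fix a basis in each $P_m$. A \emph{cell} is a set $\K=\{g^{-1}g':g,g'\in J\}$, where $J$ is a closed box with rational vertices in some $P_m$. There are countably many cells. Each cell is a compact family of uniformly Lipschitz maps, which are joined to the identity by paths within the cell.

Let $\Sigma$ be the plaque from Lemma \ref{plaque}. For every $r>0$ there is a cell $\K$ such that
\begin{equation}\label{cell}
\K x\text{ is a neighborhood of $x$ in $\Sigma$, of diameter less than }r.
\end{equation}
Indeed, $\Sigma$ is a countable union of sets $Jx$, so one of them has interior in $\Sigma$. After subdividing we can take $J$ arbitrarily small inside the original box. If $g\in J$ and $g(x)$ is an interior point of $Jx$, then $g^{-1}Jx$ is a neighborhood of $x$ in $\Sigma$. This gives \eqref{cell}.

By \eqref{cell}, any plaque through $x$ contains a neighborhood of $x$ in $\Sigma$. So the manifolds from Lemma \ref{plaque} are compatible. They make each orbit a connected, injectively immersed $C^1$ manifold in which all plaques are open. Elements of $G$ map orbits to orbits by diffeomorphisms.

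\subsection{Uniform size of the plaques.}
For each $x\in E^c$ there are a subspace $E$ from a fixed countable dense family, rational numbers $r,r'>0$, and a cell $\K$ with the following two properties. Here $P$ is the orthogonal projection to $E$, and $U$ is the open $2r$-ball around $x$.
\begin{enumerate}
\item[(1)] Any two points $y,y'$ of the $U$-plaque of $x$ satisfy $|y-y'|\le2|P(y-y')|$.
\item[(2)] $\K x\subset x+B(r)$, and $P(\K x)$ contains the closed $r'$-ball around $Px$ in $E$.
\end{enumerate}
For fixed data, the set of points $x$ satisfying (1) and (2) is closed. For (1) this holds because a path that keeps $x$ in the open ball does the same for nearby points. By Baire's theorem, the same data work for all $x$ in some nonempty open set $U_0$.

For $x\in U_0$ let $\Sigma_x$ be the part of its $U$-plaque over the open $r'$-ball around $Px$. It is open in the orbit. By (1) and (2), it is contained in $\K x$ and $P$ maps it diffeomorphically onto that ball. Consequently the orbit has dimension $\dim E$, any curve in the orbit that starts at $x$ and has length less than $r'$ stays in $\Sigma_x$, and the closed intrinsic ball of radius $r'/2$ around $x$ is compact.

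Fix $x_0\in U_0$. For $y\in E^c$ and large $j$ put $\ell=\e^{j/2}$. Composing two maps from Lemma \ref{move}(b), we get $g\in G$ such that
\begin{equation}\label{trans}
|g(y)-x_0|\le\ell^2\qquad\text{and}\qquad\|Dg-I\|\le10\eta\ \text{ on }\ y+B(3\ell).
\end{equation}
We first use one large $j$ for all $y$, so that $g(y)\in U_0$. This shows that all orbits have dimension $\dim E$ and have compact closed intrinsic balls of a uniform radius. Hence all orbits are complete.

\subsection{The orbits are graphs.}
Let $E_0$ be the tangent space to $\Sigma_{x_0}$ at $x_0$. Let $v$ be a unit vector tangent to the orbit of an arbitrary point $y$. As $j\to\infty$, we take an arc in this orbit of length at most $2\ell$ from $y$ to a point $y_1=y+\ell v+o(\ell)$. Let $g$ be as in \eqref{trans} and put $x=g(y)$.

The image of the arc starts at $x\in U_0$ and has length at most $3\ell$, so $g(y_1)\in\Sigma_x\subset\K x$. The maps in $\K$ are uniformly Lipschitz, so $g(y_1)$ is within $O(\ell^2)$ of a point $y_2\in\K x_0$. This point is $O(\ell)$-close to $x_0$, and hence lies in $\Sigma_{x_0}$. Therefore $g(y_1)-g(y)=y_2-x_0+O(\ell^2)$ is within $o(\ell)$ of $E_0$. By \eqref{trans},
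$$\mathrm{dist}(v,E_0)\le10\eta<1/2.$$

Thus the orthogonal projection from any orbit to $E_0$ is a local diffeomorphism, and the inverse of its derivative has norm at most $2$. Since the orbit is complete and connected, this projection is a covering, and hence a diffeomorphism. So the orbit is the graph of a continuous function on $E_0$, and in particular it is closed. \qed

\section{Proofs of Theorem \ref{conj} and the corollaries}

\subsection{Proof of Theorem \ref{conj}.}
We move the fixed point $h(0)$ of $f'$ to the origin and lift $h$ so that $h(0)=0$. Then $h-\Id$ is periodic and $h\circ F=F'\circ h$. We mark the objects associated with $f'$ by primes. The limit formulas give $H'^s\circ h=H^s$ and $H'^u\circ h=H^u$. So in the coordinates $\Theta$ and $\Theta'$ the map $h$ preserves each coset of $E^c$. By the assumption on the leaves, $h\circ\phi_v=\phi_v'\circ h$.

The sets $\cS_j$ and $\cS_j'$ are defined by the same formulas, with $N$ and $\mathcal N$ depending only on $L$. Hence $u=h|_{E^c}$ conjugates each element of $\cS_j$ to an element of $\cS_j'$, which is small of order $j$. By Proposition \ref{reg}, $u$ is $C^{1+\kappa}$ on $B(3/4)$. Near any point of any center leaf we have $h=g_*'\circ u\circ g_*^{-1}$, with $g_*$ as in \eqref{star}. So $h$ is uniformly $C^{1+\kappa}$ on center leaves, and its center derivative is continuous by interpolation. The same argument applies to $h^{-1}$. Thus the center derivative of $h$ is a continuous conjugacy between $Df|_{\E^c}$ and $Df'|_{\E'^c}$. \qed

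\subsection{Proof of Corollary \ref{extreme}.}
By Theorem \ref{main}(ii), an accessibility class in $\T^d$ lifts to the preimage under $H^c$ of a countable set. Hence $f$ is accessible exactly when $E^c/V=0$.

A class in $\R^d$ meets a center leaf in a connected set, which by (ii) and (iii) is a manifold of dimension $\dim V$. It is a point exactly when $V=0$. In this case $H$ is bijective and descends to a topological conjugacy.

Conversely, a conjugacy between $f$ and $L$ lifts to a map $h$ such that $h-A$ is periodic for some $A\in GL(d,\Z)$ commuting with $L$. As in the proof of (iv), $h^c$ is constant on accessibility classes. The last part of Proposition \ref{factor} gives $(Av)^c=0$ for all $v\in V$. Since $A$ is invertible and preserves $E^c$, we get $V=0$. \qed

\subsection{Proof of Corollary \ref{test}.}
By Theorem \ref{main}, $DH^c:\E^c\to E^c/V$ is continuous, surjective on each fiber, and satisfies $DH^c\circ Df=L\circ DH^c$. So the constant cocycle $L|_{E^c/V}$ is a continuous quotient of $Df|_{\E^c}$. This gives the first two statements. The last one follows from the first and Corollary \ref{extreme}. \qed

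\subsection{Proof of Corollary \ref{realize}.}
Here we use the original coordinates. Let $V_0\subset E^c$ be $L$-invariant. The eigenvalues of $L|_{V_0}$ are not real, so there is a linear map $J$ of $V_0$ which commutes with $L$ and satisfies $J^2=-I$. Choose an inner product on $\R^d$ for which $J$ is skew-symmetric, and let $P$ be the orthogonal projection to $V_0$. Let $\chi$ be a smooth function with small support which equals $1$ near $0$. The vector field $\chi(|x|^2)JPx$ is divergence free and defines a flow $\psi_t$ on $\T^d$. We set $f=\psi_t\circ L$ with small $t\ne0$.

The linear projection to $\R^d/V_0$ semiconjugates $F$ to $L$, so $V(f)\subset V_0$ by Theorem \ref{main}(iv). On the other hand, $D_0f$ preserves $V_0$ and acts on it as $e^{tJ}L$. The eigenvalues of this map have modulus one, so $V_0\subset\E^c(0)$. For small $t\ne0$ they are not eigenvalues of $L$. Hence $D_0H^c$ vanishes on $V_0$, and so $\dim V(f)\ge\dim V_0$. \qed

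\end{document}
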